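\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\labelenumi}{(\alph{enumi})}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Cond}[Thm]{Conditions}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\BA}{\mathbb A}
\newcommand{\CA}{\mathcal A}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Br}{Br}
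\DeclareMathOperator{\tr}{tr}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\sm}{\textbf{(sm)}}
\newcommand{\pt}{\textbf{(pt)}}
\newcommand{\sym}{\textbf{(sym)}}

\begin{document}
\title{Profinite completions of universal lattices and point counts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma=\SL_n(\Z[x_1,\ldots,x_d])$ be a universal lattice, with $n\ge3$. We prove three results on the finitely generated residually finite groups that have the same profinite completion as $\Gamma$. (1) For $d\ge2$ there are infinitely many of them, so that $\Gamma$ is not profinitely rigid. Our examples are linear and have property (T), and they are finitely presented if $n\ge d+4$. (2) For $n\ge4$ each such group has a canonical coefficient ring. The rings that occur are exactly the smooth $\Z$-algebras with the zeta function of affine $d$-space. (3) For $n\ge4$ and $d=1$ each such group forms a Grothendieck pair with $\Gamma$.
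\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated residually finite group. Its \emph{genus} is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with $\wh\Delta\cong\wh\Gamma$. The group $\Gamma$ is \emph{profinitely rigid} if its genus has one element. A \emph{Grothendieck pair} is an inclusion of such groups that induces an isomorphism of profinite completions.

Some arithmetic Kleinian groups are profinitely rigid \cite{BMRS}. In higher rank there are two general results. Aka \cite{Aka} showed that only finitely many arithmetic groups with the congruence subgroup property can share a profinite completion. Spitler \cite{Spitler} showed, for many lattices including $\SL_n(\Z)$, that a member of the genus forms a Grothendieck pair with an arithmetic group; see \cite{LinRep} for recent extensions. The latter method uses the rigidity of linear representations.

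We study the groups $\SL_n(\Z[x_1,\ldots,x_d])$, $n\ge3$, which Shalom \cite{Shalom} named universal lattices. They resemble higher rank lattices in many ways. For instance they have property (T), see \cite{EJ}, and their congruence kernel is central \cite{KN}. Their representations, however, move in families. We show that the profinite completion knows the deformation rings of these representations at all closed points, but not how they fit together to a scheme. As a result Aka's finiteness fails as soon as $d\ge2$.

Write $E_n(R)\subset\SL_n(R)$ for the group generated by the elementary matrices.

\begin{Thm}\label{Main}
Let $n\ge3$, $d\ge1$ and $\Gamma=\SL_n(\Z[x_1,\ldots,x_d])$.
\begin{enumerate}
\item If $d\ge2$, the genus of $\Gamma$ is infinite. More precisely, there are finitely generated domains $R_3,R_5,R_7,\ldots$ such that the groups $\Gamma,E_n(R_3),E_n(R_5),\ldots$ are pairwise non-isomorphic and have isomorphic profinite completions. These groups are linear and have property (T). For $n\ge d+4$ they are finitely presented, and $E_n(R_m)=\SL_n(R_m)$.
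\item Let $n\ge4$. Every $\Delta$ in the genus of $\Gamma$ determines a ring $R_\Delta$, and $\Delta$ maps with central kernel to the units of an Azumaya algebra of degree $n$ over $R_\Delta$. The two groups in a Grothendieck pair have isomorphic rings. The rings that occur are exactly the smooth $\Z$-algebras of relative dimension $d$ that have $q^d$ points over every finite field $\F_q$.
\item Let $n\ge4$ and $d=1$. Then every $\Delta$ in the genus of $\Gamma$ admits an embedding $\Delta\hookrightarrow\Gamma$ that is a Grothendieck pair.
\end{enumerate}
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item Infinite genera were known for metabelian groups, by Pickel \cite{Pickel}, and for finitely presented subgroups of direct products, by Bridson \cite{Bridson}. We know of no earlier infinite family of finitely presented residually finite Kazhdan groups with a common profinite completion.
\item The ring attached to $E_n(R_m)$ is $R_m$. Hence for $n\ge4$ no chain of Grothendieck pairs connects two of the groups in part (a). In particular the analogue of Spitler's theorem for $\SL_n(\Z)$ holds for $d=1$ and fails for $d\ge2$.
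\item The theorem does not decide whether $\Gamma$ is profinitely rigid for $d=1$, and it says nothing new about $\SL_n(\Z)$.
\item The description of $\wh\Gamma$ by means of Steinberg groups is due to Kassabov and Nikolov \cite{KN}. That $E_n(R)$ determines the domain $R$ is a result of classical type, see \cite{HO}; we include a short proof. Character varieties of elementary groups were studied by Rapinchuk \cite{Rap}. The local input for parts (b) and (c) is the computation of the universal deformation ring of $\SL_n$ over a local ring, by Dorobisz \cite{Dorobisz} and Eardley--Manoharmayum \cite{EM}; see also \cite{AB}.
\end{enumerate}
\end{Rem}

The article is organized as follows. In Section~\ref{Sec2} we isolate three conditions on a ring, state our results in terms of them, and deduce Theorem~\ref{Main}. Section~\ref{Sec3} verifies the conditions for the rings $R_m$, and shows that in relative dimension one they hold only for $\Z[x]$. Section~\ref{Sec4} determines the representations of degree $n$ of Steinberg groups over finite local rings. The results of Section~\ref{Sec2} are then proved in Sections~\ref{Sec5} and~\ref{Sec6}. The appendix lists the theorems that we quote.

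Theorem~\ref{Main}(c) reduces the case $d=1$, $n\ge4$ to a problem on subgroups. A negative answer to the following question would give an infinite profinitely rigid Kazhdan group.

\begin{Ques}
Does $\SL_4(\Z[x])$ form a Grothendieck pair with a proper subgroup?
\end{Ques}

\subsection*{Notation and conventions}
\begin{itemize}
\item Rings are commutative and unital, and $R,R'$ denote finitely generated rings. The profinite completion $\wh R=\prod_\Fm\wh R_\Fm$ is the product of the completions at the maximal ideals. It contains $R$, and it is determined by the functor $A\mapsto\Hom(R,A)$ on finite local rings.
\item Always $n\ge3$. The Steinberg group $\St_n(R)$ has generators $x_{ij}(r)$, and $K_2(n,R)$ is the kernel of $\St_n(R)\to E_n(R)$. The group $\St_n(R)$ is finitely generated and perfect.
\item For a ring homomorphism $f\colon R\to A$ we write $\rho_f^+\colon\St_n(R)\to\GL_n(A)$ for the induced representation, and $\rho_f^-$ for its contragredient. Both factor through $E_n(R)$.
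\item A representation over a local ring is \emph{absolutely irreducible} if its reduction is so. Equivalently, its image spans the matrix algebra.
\end{itemize}

\section{Conditions on rings and the technical results}\label{Sec2}

\begin{Cond}
Fix $d\ge1$. We consider the following conditions on $R$.
\begin{itemize}
\item[\sm] $R$ is smooth over $\Z$, of pure relative dimension $d$.
\item[\pt] $\#\Hom(R,\F_q)=q^d$ for every prime power $q$.
\item[\sym] $K_2(R)$ is generated by the symbol $\{-1,-1\}$.
\end{itemize}
\end{Cond}
The ring $\Z[x_1,\ldots,x_d]$ satisfies all three, the last by Fact~\ref{Quillen}.

\begin{Lem}\label{Counts}
Suppose that $R$ satisfies \sm. Then $\wh{R'}\cong\wh R$ if and only if $R'$ satisfies \sm\ and $\#\Hom(R',\F_q)=\#\Hom(R,\F_q)$ for all $q$.
\end{Lem}
\begin{proof}
The factors of $\wh R=\prod\wh R_\Fm$ correspond to its primitive idempotents. Condition \sm\ says that $\wh R_\Fm\cong W(R/\Fm)[[t_1,\ldots,t_d]]$ for all $\Fm$. So under \sm\ the ring $\wh R$ carries the same information as the numbers of maximal ideals with each residue field. By M\"obius inversion, these numbers carry the same information as the numbers $\#\Hom(R,\F_q)$.
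\end{proof}

The first technical result produces members of a genus and distinguishes them. It is proved in Section~\ref{Sec5}.

\begin{Thm}\label{Thm1}
For every $R$ there is a residually finite group $\Delta_n(R)$, together with surjections $\St_n(R)\to\Delta_n(R)\to E_n(R)$ that factor the natural map, such that the following hold.
\begin{enumerate}
\item If $\wh R\cong\wh{R'}$, then $\Delta_n(R)$ and $\Delta_n(R')$ have isomorphic profinite completions.
\item If $R$ satisfies \sym, then $\Delta_n(R)=E_n(R)$.
\item If $R,R'$ are domains of characteristic zero and $E_n(R)\cong E_n(R')$, then $R\cong R'$.
\end{enumerate}
\end{Thm}

The second result concerns an arbitrary member of the genus. It is proved in Section~\ref{Sec6}.

\begin{Thm}\label{Thm2}
Let $n\ge4$ and suppose that $R$ satisfies \sm. To every finitely generated group $\Delta$ with $\wh\Delta\cong\wh{E_n(R)}$ one can attach a finitely generated ring $R_\Delta$, depending only on $\Delta$ and $n$, with the following properties.
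\begin{enumerate}
\item $\wh{R_\Delta}\cong\wh R$.
\item There are an Azumaya algebra $\CA$ of degree $n$ over $R_\Delta$ and a homomorphism $\Delta\to\CA^\times$ such that the induced map
\[\wh\Delta\longrightarrow(\CA\otimes\wh{R_\Delta})^\times\cong\GL_n(\wh{R_\Delta})\]
has central kernel and image $\SL_n(\wh{R_\Delta})$.
\item If a homomorphism $\Delta'\to\Delta$ of such groups induces an isomorphism of profinite completions, then $R_{\Delta'}\cong R_\Delta$.
\item If $\Delta$ is $\Delta_n(R')$ or $E_n(R')$, then $R_\Delta\cong R'$.
\end{enumerate}
\end{Thm}

Together with Lemma~\ref{Counts} these theorems give the following.

\begin{Cor}
Let $n\ge4$, and let $R$ and $R'$ satisfy \sm\ and \sym. Then $E_n(R)$ and $E_n(R')$ have isomorphic profinite completions if and only if $R$ and $R'$ have the same number of points over every finite field.
\end{Cor}

\begin{proof}[Proof of Theorem~\ref{Main}]
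Put $P=\Z[x_1,\ldots,x_d]$. By Fact~\ref{Groups} and Theorem~\ref{Thm1}(b) we have $\Gamma=E_n(P)=\Delta_n(P)$.

(a) For odd $m\ge3$, Propositions~\ref{Geometry} and~\ref{Ktheory} provide a domain $R_m$ that satisfies \sm, \pt\ and \sym\ and has class group $\Z/m$. Lemma~\ref{Counts} gives $\wh{R_m}\cong\wh P$. Hence $\wh{E_n(R_m)}\cong\wh\Gamma$ by Theorem~\ref{Thm1}(a),(b). The class groups show that $P,R_3,R_5,\ldots$ are pairwise non-isomorphic, and by Theorem~\ref{Thm1}(c) so are their elementary groups.

These groups are linear over the fields of fractions, and they have property (T) by Fact~\ref{Groups}. Let $n\ge d+4$. Since $\dim R_m=d+1$, Fact~\ref{Stability} and Proposition~\ref{Ktheory} show that $E_n(R_m)=\SL_n(R_m)$ and that $K_2(n,R_m)$ is finite. The same holds for $P$. Finite presentability now follows from Fact~\ref{Groups}.

(b) Apply Theorem~\ref{Thm2} with $R=P$. The ring $R_\Delta$ satisfies \sm\ and \pt\ by Lemma~\ref{Counts}. The kernel of $\Delta\to\CA^\times$ is central because $\Delta$ embeds in $\wh\Delta$. Conversely, let $R'$ satisfy \sm\ and \pt. Then $\Delta_n(R')$ lies in the genus of $\Gamma$ by Lemma~\ref{Counts} and Theorem~\ref{Thm1}(a), and its ring is $R'$ by Theorem~\ref{Thm2}(d).

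(c) By Proposition~\ref{Line} we have $R_\Delta\cong\Z[x]$ and $\CA\cong M_n(\Z[x])$. The abelianization of $\Delta$ is finitely generated and has no non-trivial finite quotient, so it is trivial. Thus Theorem~\ref{Thm2}(b) gives a homomorphism $\phi\colon\Delta\to\Gamma$ such that the composite
\[\wh\Delta\xrightarrow{\ \wh\phi\ }\wh\Gamma\longrightarrow\SL_n(\wh P)\]
is surjective. The second arrow has central kernel by Lemma~\ref{Quotients}. Hence the image of $\wh\phi$ contains all commutators of $\wh\Gamma$. As $\Gamma$ is perfect, $\wh\phi$ is surjective.

Now $\wh\Delta\cong\wh\Gamma$, and a surjective endomorphism of a finitely generated profinite group is bijective. So $\wh\phi$ is an isomorphism. Since $\Delta$ is residually finite, $\phi$ is injective.
\end{proof}

\section{Discussion of the conditions}\label{Sec3}

\subsection{Conditions \sm\ and \pt}

Let $d\ge2$ and $m\ge2$. Grade $S=\Z[x,y,z]$ by $\deg x=\deg z=1$ and $\deg y=m-1$. Then $F=z^m-xy$ is homogeneous of degree $m$. We define
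\[R_m:=S[1/F]_0\,[x_3,\ldots,x_d],\qquad X_m:=\Spec R_m,\]
where the index $0$ denotes the part of degree zero. Thus $R_m$ is a finitely generated domain. For $d=2$ the scheme $X_m$ is the complement of the curve $F=0$ in a weighted projective plane. Its complex fiber is a familiar $\Q$-acyclic surface, an affine pseudo-plane in the terminology of Miyanishi and Masuda. What matters for us is that $X_m$ is smooth at all primes, including those that divide $m$.

\begin{Prop}\label{Geometry}
The ring $R_m$ satisfies \sm\ and \pt, and its class group is $\Z/m$.
\end{Prop}
\begin{proof}
Since $F\in(x,z)$, the open sets $U=\{x\ne0\}$ and $V=\{z\ne0\}$ cover $X_m$. Put $s=z/x$ and $u=F/x^m$. As $y/x^{m-1}=s^m-u$, we have
\[U=\Spec\Z[u^{\pm1},s,x_3,\ldots,x_d].\]
With $v=x/z$ and $w=y/z^{m-1}$ we have
\[V=\Spec\Z[v,w,(1-vw)^{-1},x_3,\ldots,x_d].\]
This proves \sm. The complement of $U$ is the divisor $D=\{v=0\}\subset V$, and $D\cong\BA^{d-1}_\Z$. Hence
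\[\#X_m(\F_q)=(q-1)q^{d-1}+q^{d-1}=q^d.\]
Finally, $U$ is factorial with unit group $\pm u^\Z$, and $u=(1-vw)/v^m$ has divisor $-mD$. So the class group is generated by $D$, subject only to $mD=0$.
\end{proof}

\subsection{Condition \sym}

\begin{Prop}\label{Ktheory}
If $m$ is odd, then $K_i(\Z)\to K_i(R_m)$ is an isomorphism for $i=1,2$. In particular $SK_1(R_m)=0$, and $R_m$ satisfies \sym.
\end{Prop}
\begin{proof}
We use the localization sequence of Fact~\ref{Quillen},
\[K_{i+1}(U)\xrightarrow{\ \partial\ }K_i(D)\longrightarrow K_i(X_m)\longrightarrow K_i(U)\xrightarrow{\ \partial\ }K_{i-1}(D).\]
Here $K_j(D)=K_j(\Z)$ and $K_j(U)=K_j(\Z)\oplus K_{j-1}(\Z)\cdot[u]$. The first summand comes from $X_m$, so $\partial$ vanishes on it. The element $\partial[u]\in K_0(D)=\Z$ is, up to sign, the order of $u$ along $D$. By $K_*(\Z)$-linearity, $\partial$ is therefore multiplication by $\pm m$ on the second summand.

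Multiplication by the odd number $m$ is bijective on $K_1(\Z)\cong K_2(\Z)\cong\Z/2$, and it is injective on $K_0(\Z)$. Hence for $i=1,2$ the left map $\partial$ is surjective, and the right one has kernel $K_i(\Z)$.
\end{proof}

\subsection{Relative dimension one}

Results of the following kind are well known in the theory of $\BA^1$-fibrations. We give a direct proof.

\begin{Prop}\label{Line}
If $R$ satisfies \sm\ and \pt\ for $d=1$, then $R\cong\Z[x]$. Every Azumaya algebra over $\Z[x]$ is a matrix algebra.
\end{Prop}
\begin{proof}
For each prime $p$, the scheme $\Spec R/p$ is a smooth affine curve with $p^k$ points over $\F_{p^k}$ for all $k$. In Weil's formula for these numbers, compare the terms of absolute value $p^k$, $p^{k/2}$ and $1$. One finds that the curve is geometrically connected, has genus zero, and has exactly one geometric point at infinity. So it is $\BA^1_{\F_p}$. By spreading out a smooth completion, the generic fiber has the same three properties. Hence $R\subset R\otimes\Q=\Q[t]$, and we may take $t\in R$. As $R$ is finitely generated, $R[1/N]=\Z[1/N][t]$ for some $N\ge1$.

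Let $p$ divide $N$. If $t$ is congruent modulo $pR$ to an integer $c$, replace $t$ by $(t-c)/p$. This does not change $\Z[1/p][t]$. The procedure stops: each step divides the non-zero element $dt$ of the invertible module $\Omega_{R/\Z}$ by $p$, and $\bigcap_kp^k\Omega_{R/\Z}=0$.

When it has stopped, $t$ is non-constant in the polynomial ring $R/p$. So $\F_p[t]\to R/p$ is injective, which means that $R/\Z[t]$ has no $p$-torsion. After treating all primes dividing $N$ in turn, we have $R=\Z[t]$.

For the second assertion, $\Br(\Z[x])$ injects into $\Br(\Q[x])=\Br(\Q)$ by \cite{AG}. A class is thus determined by its value at $x=0$, which lies in $\Br(\Z)=0$. So an Azumaya algebra over $\Z[x]$ is the endomorphism algebra of a projective module, and such a module is free by \cite{Ses58}.
\end{proof}

\section{Preparations}\label{Sec4}

\begin{Lem}\label{Points}
Let $g\colon Y\to Y'$ be a morphism of schemes of finite type over $\Z$. If $Y(A)\to Y'(A)$ is bijective for every finite local ring $A$, then $g$ is an isomorphism.
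\end{Lem}
\begin{proof}
Closed points have finite residue fields, and an open set that contains all closed points is the whole scheme. By the infinitesimal criterion, $g$ is \'etale at all closed points, and hence everywhere. The diagonal $Y\to Y\times_{Y'}Y$ is therefore an open immersion, and its image contains all closed points. So $g$ is an \'etale monomorphism, that is, an open immersion. Its image also contains all closed points.
\end{proof}

\begin{Lem}\label{Quotients}
\begin{enumerate}
\item If $A$ is a finite local ring with residue field $k$ of characteristic $p$, then $\St_n(A)\to\SL_n(k)$ is surjective, and its kernel is a finite $p$-group.
\item $\wh{\St_n(R)}=\varprojlim\St_n(R/I)$, where $I$ runs through the ideals of finite index.
\item The map $\wh{E_n(R)}\to\SL_n(\wh R)$ is surjective with central kernel.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) We have $E_n(A)=\SL_n(A)$, and the kernel of $\SL_n(A)\to\SL_n(k)$ is a $p$-group. Write $A^\times=\langle\zeta\rangle\times(1+\Fm_A)$ with $\zeta$ of order prime to $p$. By Fact~\ref{Symbols} the group $K_2(n,A)$ is finite abelian, its prime-to-$p$ part is generated by $\{\zeta,\zeta\}$, and $\{\zeta,\zeta\}^2=1$. This settles the case $p=2$.

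For odd $p$, the set $k\setminus\{0,1\}$ contains more non-squares than squares. So there is $a\in A$ such that $a$ and $1-a$ both reduce to non-squares. The prime-to-$p$ component of the relation $\{a,1-a\}=1$ gives $\{\zeta,\zeta\}=1$.

(b) Let $N\subset\St_n(R)$ be normal of finite index, and put $I_{ij}=\{r\mid x_{ij}(r)\in N\}$. The relations $[x_{ij}(r),x_{jl}(s)]=x_{il}(rs)$ show that all $I_{ij}$ are equal to one ideal $I$, which has finite index. Hence $\St_n(R)/N$ is a quotient of $\St_n(R/I)$. The latter group is finite by (a) and Fact~\ref{Symbols}.

(c) By (b) and Fact~\ref{Symbols} the assertion holds for $\wh{\St_n(R)}$. It passes to the quotient $\wh{E_n(R)}$.
\end{proof}

Direct computation gives, for $f\colon R\to A$ and $r\in R$,
\begin{equation}\label{Trace}
\tr\rho_f^\pm\bigl(x_{12}(r)x_{21}(1)\bigr)=n+f(r).
\end{equation}
Moreover $x_{12}(1)x_{23}(1)x_{31}(1)$ has trace $n+1$ under $\rho_f^+$ and trace $n$ under $\rho_f^-$. So for $A\ne0$ the conjugacy class of $\rho_f^\pm$ determines both $f$ and the sign.

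\begin{Lem}\label{Irreducible}
Let $\rho$ be a non-trivial irreducible representation of $\St_n(R)$ over $\overline\F_p$, of dimension at most $n$. If $n=3$, assume that $\SL_3(\F_2)$ is not a composition factor of its image. Then $\rho\cong\rho_f^\pm$ for some $f\colon R\to\overline\F_p$ and some sign.
\end{Lem}
\begin{proof}
The image of $\rho$ is finite. So $\rho$ factors through a finite product $\prod_i\St_n(A_i)$, where $A_i$ is a finite local quotient of $R$ with residue field $k_i$.

Suppose that $\St_n(A_i)$ acts non-trivially and that $k_i$ has characteristic different from $p$. The subgroup $T\cong A_i^{n-1}$ generated by the $x_{1j}(a)$ normally generates $\St_n(A_i)$. So it acts non-trivially, and it acts semisimply. Hence a non-trivial character $\chi$ of $T$ occurs in $\rho$. The $x_{jl}(a)$ with $j,l\ge2$ normalize $T$, and so the whole $E_{n-1}(A_i)$-orbit of $\chi$ occurs.

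Write $\chi$ as a tuple of characters of $A_i$, and let $M\ne0$ be the $A_i$-module that they generate. A surjection $M\to k_i$ maps the orbit of $\chi$ onto $k_i^{n-1}\setminus\{0\}$. Thus $(\#k_i)^{n-1}-1\le n$, which forces $n=3$ and $k_i=\F_2$. In that case the image of $\St_3(A_i)$ is a non-trivial perfect normal subgroup of the image of $\rho$. By Lemma~\ref{Quotients}(a) it has $\SL_3(\F_2)$ as a composition factor, which we excluded.

So only factors of residue characteristic $p$ act non-trivially. Normal $p$-subgroups act trivially, and by Lemma~\ref{Quotients}(a) the representation $\rho$ factors through the product of the corresponding groups $\SL_n(k_i)$. By Steinberg's theorems \cite{Steinberg}, it is a tensor product of Frobenius twists of restricted irreducible representations of the algebraic group $\SL_n$. A non-trivial restricted irreducible representation has dimension at least $n$, with equality only for the natural representation and its dual. The lemma follows.
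\end{proof}

Fact~\ref{Deformation} describes the deformations of these representations for $\SL_n$. To use it for Steinberg groups, we must show that $K_2$ acts trivially in every deformation. The determinant does not suffice for this when $p$ divides $n$.

\begin{Prop}\label{Lifts}
Let $A$ be a finite local ring with residue field $k$. Let $\rho\colon\St_n(R)\to\GL_n(A)$ be a representation whose reduction becomes isomorphic over $\overline k$ to some $\rho_{\bar f}^\pm$. If $n=3$, assume that $k$ has odd characteristic. Then $\rho$ is conjugate to $\rho_f^\pm$ for a unique $f\colon R\to A$.
\end{Prop}
\begin{proof}
Uniqueness follows from \eqref{Trace}. Passing to the contragredient, we may assume that the sign is $+$. By \eqref{Trace} the map $\bar f$ takes values in $k$. By the Noether--Deuring theorem we may then assume that $\rho$ reduces to $\rho_{\bar f}^+$.

As before, $\rho$ factors through a product $\prod_i\St_n(A_i)$ indexed by distinct maximal ideals of $R$. Let $A_0$ be the factor that belongs to $\ker\bar f$. The other factors are perfect and map to the $p$-group $1+M_n(\Fm_A)$, so they act trivially. We may thus assume that $R=A_0$ is finite and local.

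We use induction on the length of $A$, the case $A=k$ being clear. Otherwise let $J\subset\Fm_A$ be a minimal non-zero ideal, so that $J^2=0$. After conjugation, $\rho\bmod J$ is induced by a ring homomorphism. For $a,b\in R^\times$ we can therefore write
\[\rho(h_{12}(a))=D_1(1+Z_1),\qquad\rho(h_{13}(b))=D_2(1+Z_2),\]
with $D_1,D_2$ diagonal and $Z_1,Z_2\in M_n(J)$. By Fact~\ref{Symbols}, $\rho(\{a,b\})$ is the commutator of these two matrices. It equals
\[1+\bigl({}^{D_1}Z_1-{}^{D_1D_2}Z_1\bigr)+\bigl({}^{D_1D_2}Z_2-{}^{D_2}Z_2\bigr),\]
where the superscripts denote conjugation. Conjugation by a diagonal matrix preserves diagonal entries. Hence all diagonal entries of $\rho(\{a,b\})$ are $1$.

On the other hand $\{a,b\}$ is central and the image of $\rho$ spans $M_n(A)$, so $\rho(\{a,b\})$ is scalar. It is therefore trivial. The symbols generate $K_2(n,R)$, and so $\rho$ factors through $\SL_n(R)$. Now Fact~\ref{Deformation} applies.
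\end{proof}

\begin{Cor}\label{AllReps}
Let $n\ge4$ and let $A$ be a finite local ring. Every non-trivial representation $\St_n(R)\to\GL_n(A)$ is absolutely irreducible. The assignment $(f,\pm)\mapsto\rho_f^\pm$ is a bijection from $\Hom(R,A)\times\{\pm\}$ to the set of conjugacy classes of such representations.
\end{Cor}
\begin{proof}
If the reduction is not absolutely irreducible, then by Lemma~\ref{Irreducible} all its composition factors over $\overline k$ are trivial. The image is then a perfect $p$-group, and hence trivial. The rest follows from Lemma~\ref{Irreducible}, Proposition~\ref{Lifts} and the remark after \eqref{Trace}.
\end{proof}

\section{Elementary groups with equal completions}\label{Sec5}

Let $G_n(R)$ be the quotient of $\St_n(R)$ by the normal closure of $c=\{-1,-1\}$. We define $\Delta_n(R)$ as the image of $G_n(R)$ in its profinite completion. It is residually finite and has the same completion as $G_n(R)$. The group $E_n(R)$ is a residually finite quotient of $G_n(R)$, and hence a quotient of $\Delta_n(R)$.

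\begin{proof}[Proof of Theorem~\ref{Thm1}]
(a) Lemma~\ref{Quotients}(b) gives
\begin{equation}\label{Completion}
\wh{\Delta_n(R)}=\varprojlim_I\ \St_n(R/I)/\langle c\rangle.
\end{equation}
The right hand side depends only on the inverse system of the finite rings $R/I$, that is, on $\wh R$.

(b) By Fact~\ref{Stability} we have $K_2(n,R/I)=K_2(R/I)$. So the map $K_2(n,R)\to K_2(n,R/I)$ factors through the stable group $K_2(R)$. Under \sym\ its image lies in $\langle c\rangle$. By \eqref{Completion}, $K_2(n,R)$ then has trivial image in $\Delta_n(R)$. Note that we need no information on the unstable group $K_2(n,R)$ itself.

(c) Let $\theta\colon E_n(R)\to E_n(R')$ be an isomorphism. Choose a maximal ideal $\Fm$ of $R'$ whose residue field $k$ has odd characteristic. The composite $\St_n(R)\to E_n(R')\to\SL_n(k)$ is surjective. For $n=3$, the only non-abelian composition factor of its image is $\mathrm{PSL}_3(k)$, which has larger order than $\SL_3(\F_2)$. So Lemma~\ref{Irreducible} applies.

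We use Proposition~\ref{Lifts} for the rings $R'/\Fm^j$ and pass to the limit. This gives a homomorphism $f\colon R\to\wh{R'}_\Fm$ and a sign such that
\[\tr\theta(g)=f(\tr g^{\pm1})\qquad\text{for all }g\in E_n(R).\]
By \eqref{Trace}, the traces of $E_n(R)$ fill out $R$, and likewise for $R'$. The domain $R'$ embeds in $\wh{R'}_\Fm$. It follows that $f(R)=R'$. By symmetry $R$ is also a quotient of $R'$. A surjective endomorphism of a noetherian ring is injective, and hence $R\cong R'$.
\end{proof}

\section{The ring attached to a member of the genus}\label{Sec6}

In this section $n\ge4$, the ring $R$ satisfies \sm, and $\Delta$ is a finitely generated group with a fixed isomorphism $\wh\Delta\cong\wh{E_n(R)}$. Since $\Delta$ is finitely generated, its absolutely irreducible representations of degree $n$ form a scheme $Y(\Delta)$ of finite type over $\Z$; see Fact~\ref{Moduli}. We obtain $R_\Delta$ from this scheme.

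Homomorphisms from $\Delta$ to finite groups depend only on $\wh\Delta$. So Corollary~\ref{AllReps} gives bijections
\begin{equation}\label{YPoints}
Y(\Delta)(A)=\Hom(R,A)\times\{\pm\},
\end{equation}
natural in the finite local ring $A$. The contragredient defines an involution $\iota$ of $Y(\Delta)$, and under \eqref{YPoints} it changes the sign.

\begin{Lem}\label{Affine}
The scheme $Y(\Delta)$ is affine and smooth over $\Z$.
\end{Lem}
\begin{proof}
By \eqref{YPoints}, its completed local rings at closed points are those of $R$. So it is smooth. The trivial representation defines a morphism
\[\Spec\Z\ \sqcup\ \Rep^\irr(\Delta)\longrightarrow\Rep(\Delta).\]
This is an isomorphism by Corollary~\ref{AllReps} and Lemma~\ref{Points}. Hence $\Rep^\irr(\Delta)$ is defined by a $\PGL_n$-invariant idempotent. By Fact~\ref{Moduli}, $Y(\Delta)$ is the open and closed subscheme of the affine quotient that is defined by the same idempotent.
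\end{proof}

We define $R_\Delta$ as the ring of $\iota$-invariant regular functions on $Y(\Delta)$. It is finitely generated and depends only on $\Delta$ and $n$.

The isomorphism $\wh\Delta\cong\wh{E_n(R)}$ may interchange a representation and its dual at an arbitrary set of maximal ideals. So the sign in \eqref{YPoints} need not be locally constant on $Y(\Delta)$, and the next lemma requires an argument.

\begin{Lem}\label{Split}
There is an open and closed subscheme $Y\subset Y(\Delta)$ with $Y(\Delta)=Y\sqcup\iota Y$. In particular $Y\cong\Spec R_\Delta$.
\end{Lem}
\begin{proof}
The fixed scheme of $\iota$ has no closed points, so it is empty. Therefore $Y(\Delta)\to\Spec R_\Delta$ is an \'etale double cover, and $R_\Delta$ is smooth over $\Z$.

A point of $\Spec R_\Delta$ over $\F_q$ is an $\iota$-orbit in $Y(\Delta)(\overline\F_q)$ that is stable under the $q$-Frobenius. By the naturality of \eqref{YPoints}, Frobenius preserves the sign. So it fixes both members of the orbit. Thus all closed points split in the cover. By Fact~\ref{Chebotarev} the cover is trivial over each connected component.
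\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
(a) For a finite local ring $A$, the set $\Hom(R_\Delta,A)=Y(A)$ contains exactly one member of each $\iota$-orbit of $Y(\Delta)(A)$. Forgetting the sign in \eqref{YPoints} therefore gives a natural bijection $\Hom(R_\Delta,A)\to\Hom(R,A)$. It is induced by an isomorphism $\alpha\colon\wh R\to\wh{R_\Delta}$.

(b) Let $\Delta\to\CA^\times$ be the restriction to $Y$ of the universal object on $Y(\Delta)$. Let $\Fm$ be a maximal ideal of $R_\Delta$. The algebra $\CA$ splits over the completion at $\Fm$. By the definition of $\alpha$, the resulting representation of $\wh\Delta\cong\wh{E_n(R)}$ is conjugate to $\rho_\alpha^\pm$ modulo every power of $\Fm$, with a sign that depends only on $\Fm$. By compactness the two are conjugate over the completion.

Hence $\wh\Delta\to\GL_n(\wh{R_\Delta})$ is the natural map $\wh{E_n(R)}\to\SL_n(\wh R)$ followed by an isomorphism onto $\SL_n(\wh{R_\Delta})$. We conclude by Lemma~\ref{Quotients}(c).

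(c) By Lemma~\ref{Points}, the restriction morphism $\Rep(\Delta)\to\Rep(\Delta')$ is an isomorphism. It commutes with conjugation and with the contragredient. It also preserves the trivial representation, and hence its complement $\Rep^\irr$. So it induces an isomorphism $Y(\Delta)\cong Y(\Delta')$ that commutes with $\iota$.

(d) The two representations $\rho^\pm_{\mathrm{id}}$ of $\Delta$ over $R'$ define a morphism
\[\Spec R'\sqcup\Spec R'\longrightarrow Y(\Delta).\]
It is an isomorphism by Lemma~\ref{Points} and Corollary~\ref{AllReps}, applied to $R'$. The involution $\iota$ exchanges the two copies, and hence $R_\Delta\cong R'$.
\end{proof}

\appendix
\section{Appendix. Results from the literature}

\begin{Fact}\label{Groups}
For $n\ge3$ one has $\SL_n(\Z[x_1,\ldots,x_d])=E_n(\Z[x_1,\ldots,x_d])$ by \cite{Suslin}. For a finitely generated ring $R$, the group $\St_n(R)$ has property (T) if $n\ge3$, by \cite{EJ}. It is finitely presented if $n\ge4$, by \cite{RS}.
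\end{Fact}

\begin{Fact}[Stability, \cite{Vaserstein,vdK}]\label{Stability}
Let $A$ be noetherian of dimension $\delta$, and let $n\ge\delta+3$. Then $\SL_n(A)/E_n(A)\to SK_1(A)$ and $K_2(n,A)\to K_2(A)$ are bijective.
\end{Fact}

\begin{Fact}[Symbols, {\cite{DS} and \cite[III.5]{Weibel}}]\label{Symbols}
For a unit $a$ of $A$, the standard element $h_{ij}(a)\in\St_n(A)$ maps to a diagonal matrix. The symbol $\{a,b\}=[h_{12}(a),h_{13}(b)]$ is bimultiplicative and antisymmetric in $K_2(A)$, and $\{a,1-a\}=1$ if $1-a$ is a unit. If $A$ is local, the symbols generate $K_2(A)$. The group $K_2(A)$ is central in the stable Steinberg group, and $K_2$ commutes with finite products.

For finite rings $A$ and $n\ge3$, Fact~\ref{Stability} transfers these statements to $K_2(n,A)\subset\St_n(A)$. In particular $\St_n$ commutes with finite products of finite rings.
\end{Fact}

\begin{Fact}[{\cite{Quillen} and \cite[III.5, V.6]{Weibel}}]\label{Quillen}
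One has $K_1(\Z)=\{\pm1\}$, and $K_2(\Z)\cong\Z/2$ is generated by $\{-1,-1\}$. If $A$ is regular noetherian, then
\[K_i(A[t])=K_i(A),\qquad K_i(A[u^{\pm1}])=K_i(A)\oplus K_{i-1}(A)\cdot[u].\]
If $D$ is a regular closed subscheme of a regular affine noetherian scheme $X$, there is a long exact localization sequence relating the $K$-groups of $D$, $X$ and $X\setminus D$. It is a sequence of $K_*(\Z)$-modules.
\end{Fact}

\begin{Fact}[{\cite{Dorobisz}; see also \cite{EM,AB}}]\label{Deformation}
Let $A_0$ be a complete noetherian local ring with finite residue field $k_0$. Let $n\ge3$ and $(n,k_0)\ne(3,\F_2)$. Then the inclusion $\SL_n(A_0)\subset\GL_n(A_0)$ is the universal deformation of its reduction.

Universal deformation rings commute with finite extension of the residue field. So if $A$ is a finite local ring whose residue field contains $k_0$, then every continuous lift of this reduction to $A$ is conjugate to one induced by a ring homomorphism $A_0\to A$.
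\end{Fact}

\begin{Fact}[Moduli of representations, \cite{Procesi,Ses77,Nakamoto}]\label{Moduli}
Let $\Delta$ be a finitely generated group. The scheme $\Rep(\Delta)=\Hom(\Delta,\GL_n)$ is affine and of finite type over $\Z$. It surjects onto the spectrum of its ring of $\PGL_n$-invariants, which is also of finite type. The absolutely irreducible locus $\Rep^\irr(\Delta)$ is the inverse image of an open subscheme $Y(\Delta)$ of this spectrum, and it is a $\PGL_n$-torsor over $Y(\Delta)$.

By descent, $Y(\Delta)$ carries an Azumaya algebra of degree $n$ with a universal homomorphism from $\Delta$ to its units. Over a finite local ring $A$ all $\PGL_n$-torsors are trivial. So $Y(\Delta)(A)$ is the set of conjugacy classes of absolutely irreducible representations $\Delta\to\GL_n(A)$.
\end{Fact}

\begin{Fact}[Chebotarev's theorem, \cite{Serre}]\label{Chebotarev}
Let $X$ be a connected normal scheme of finite type over $\Z$. A finite \'etale Galois cover of $X$ in which all closed points split completely is trivial.
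\end{Fact}

\end{document}
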